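\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\VinBun}{VinBun}
\DeclareMathOperator{\Vin}{Vin}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\newcommand{\tBun}{\widetilde{\Bun}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\BA}{\mathbb A}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CV}{\mathcal V}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
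\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\Fs}{\mathfrak s}
\newcommand{\cu}{\check{\mathfrak u}}
\newcommand{\half}{\tfrac12}
\newcommand{\tM}{\underset{\Bun_M}{\times}}
\newcommand{\bM}{\underset{\Bun_M}{\boxtimes}}

\begin{document}

\title[Nearby cycles on $\VinBun_G$]{The nearby cycles of the Drinfeld--Lafforgue--Vinberg degeneration as an intermediate extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group with simply connected derived group. We determine the nearby cycles sheaf $\Psi$, together with its monodromy, in every direction of the Drinfeld--Lafforgue--Vinberg degeneration of $\Bun_G$. Near an explicit open subset of the special fiber the family is a product of nodes, and we prove that $\Psi$ is the intermediate extension from this subset of a product of Picard--Lefschetz sheaves. Schieder had described the associated graded of $\Psi$, for $\SL_2$ and then for the principal direction. We also compute this associated graded for all parabolic directions, and we construct a filtration of $\Psi$ by sheaves of Wakimoto type. The latter filtration exists for torsion coefficients as well.
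\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $X$ be a smooth projective curve and let $G$ be a reductive group of semisimple rank $r$. The Drinfeld--Lafforgue--Vinberg degeneration is a family $\VinBun_G\to\BA^r$ with general fiber $\Bun_G$. A nonzero tuple $\gamma=(m_i)$ of non-negative integers defines a curve $t\mapsto(t^{m_i})$ in $\BA^r$, and hence a one-parameter degeneration of $\Bun_G$. Its special fiber depends only on the parabolic $P$ whose Levi subgroup $M$ has the simple roots $\alpha_i$ with $m_i=0$. Let $\Psi$ be the nearby cycles of the constant sheaf.

The main theorem of Schieder's article \cite{Sch1} expresses $\gr\Psi$, the associated graded of the weight-monodromy filtration, in terms of Picard--Lefschetz oscillators when $G=\SL_2$. In \cite{Sch3} he extends this to arbitrary $G$ in the principal direction $\gamma=(1,\dots,1)$, where $P$ is the Borel subgroup. For the other parabolics he computes the stalks of $\Psi$ in \cite{Sch2}. Two questions remain: what are the composition factors in the other directions, and how are they glued together to form $\Psi$? We answer both.

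\subsection{Main results about the nearby cycles}

The precise statements are in Section \ref{s:statements}.

\subsubsection{The sheaf $\Psi$ itself}
A point of the special fiber has a \emph{defect}, which is a modification of $M$-bundles on $X$. The \emph{nodal locus} $\CN$ is the open set where this modification is given by simple coroots at distinct points of $X$. Near $\CN$ the family is smooth-locally of the form
$$x_1y_1=t^{m_{i_1}},\quad\dots,\quad x_ny_n=t^{m_{i_n}},$$
so that $\Psi|_\CN$ is locally an exterior product of copies of the classical Picard--Lefschetz sheaf. Theorem A asserts that, with $\Ql$-coefficients,
$$\Psi\;=\;u_{!*}(\Psi|_\CN),\qquad u:\CN\hookrightarrow\text{special fiber}.$$
This determines $\Psi$, with all its extension data and its monodromy operator. It also shows that the monodromy operator is a linear function of $\gamma$.

\subsubsection{The associated graded}
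Theorem B computes $\gr\Psi$, with its Lefschetz-$\mathfrak{sl}_2$ action, for all $G$, $P$ and $\gamma$. The oscillators that occur are built from the nilradical $\cu$ of the dual parabolic by the geometric Satake equivalence for $M$.

For $\SL_2$ every composition factor meets $\CN$, so in that case the displayed formula is a formal consequence of \cite{Sch1}. In higher rank this is no longer so. Each non-simple graded piece of $\cu$ contributes composition factors supported outside $\CN$, and Theorem A says that the intermediate extension creates all of them.

\subsubsection{The Wakimoto filtration}
Theorem C gives a second filtration of $\Psi$, indexed by the lattice $\pi_1(M)$. Each graded piece is a product of a $*$-extension on Drinfeld's compactification $\tBun_P$ and a $!$-extension on $\tBun_{P^-}$. This theorem also holds with coefficients $\BZ/\ell^n$. The intermediate extension formula, on the other hand, is false for torsion coefficients (Subsection \ref{ss:torsion}), and for such coefficients we do not determine the extensions between the graded pieces.

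\subsection{Relation to earlier work}

For $P=B$ and $\gamma=(1,\dots,1)$, Theorem B is the main theorem of \cite{Sch3}. In characteristic zero, Chen \cite{Ch} characterizes the analogue of $\Psi$ on the affine Grassmannian as the unit of a duality between two semi-infinite categories of D-modules. In that setting his result shows that the underlying object is independent of $\gamma$. Together with the stalk formula of \cite{Sch2}, it is the closest precedent for Theorem C(a).

Theorem C is modeled on the Wakimoto filtration of central sheaves due to Arkhipov and Bezrukavnikov \cite{AB}, whose work also contains the idea of commuting nearby cycles with hyperbolic restriction. Tilting properties of nearby cycles in related situations were found by Nadler \cite{Na} and Campbell \cite{Ca}.

The vanishing result behind Theorem A, Proposition \ref{p:top}, is a geometric counterpart of the fact that $\cu$ is generated by its simple graded pieces. For $P=B$ this link comes from the description of $j_!\IC_{\Bun_B}$ by a Chevalley complex, due to Braverman and Gaitsgory \cite{BG2}; see F{\ae}rgeman and Hayash \cite{FH} for related parabolic results. We give a direct proof that does not use these descriptions.

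\subsection{Proofs via local models}

We use the local models of \cite{Sch2}. They carry two commuting contracting actions of $\BG_m$, whose ratio preserves the map to $\BA^1$ and has no fixed points on the general fiber. The corresponding hyperbolic restriction of $\Psi$ therefore vanishes, and this yields Theorem C. Theorem B follows from Theorem C and the stalk computation of \cite{BFGM}. Theorem A then reduces to the vanishing of one cohomology group of a space of based maps $\BP^1\to G/P$. We prove this vanishing by combining weights with localization in equivariant cohomology.

\subsection{Structure of the article}

Section \ref{s:degeneration} recalls the degeneration, and Section \ref{s:statements} states the theorems. Section \ref{s:local} treats the local models. Theorems C, B and A are proved in Sections \ref{s:wakimoto}, \ref{s:graded} and \ref{s:intermediate}, in this order.

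\subsection{Notation and conventions}\label{ss:conventions}

The curve $X$ and the split group $G$ are defined over a finite field of characteristic $p$, and we work over its algebraic closure $k$. As in \cite{BFGM} and \cite{Sch2}, we assume that $[G,G]$ is simply connected. The coefficient ring $E$ is $\Ql$ or $\BZ/\ell^n$, with $\ell\neq p$. For $E=\Ql$ we use Weil sheaves, fix a half Tate twist, and normalize IC-sheaves to have weight $0$. For finite $E$ we omit Tate twists.

Assertions about filtrations, direct sums and Grothendieck groups are meant on every quasi-compact open substack. We disregard nilpotents and universal homeomorphisms. The symbol $\boxtimes_{\Bun_M}$ is the $*$-restriction of the exterior product to the fiber product, shifted by $[-\dim\Bun_M]$ and twisted by $(-\half\dim\Bun_M)$. We write $\Maps_{gen}(X,\mathcal Y\supset\mathcal Y^\circ)$ for the stack of maps that send the generic point of $X$ into the open substack $\mathcal Y^\circ$.

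We often use the \emph{contraction principle} \cite{Br,DG}. Suppose that the multiplicative monoid $\BA^1$ acts on a separated scheme $Y$ of finite type. Let $s$ be the inclusion of the fixed locus and $q$ the retraction given by $0\in\BA^1$. Then $q_*=s^*$ and $q_!=s^!$ on $\BG_m$-equivariant complexes. Moreover $q$ is affine \cite[Theorem A]{Ri}.

\section{The Drinfeld--Lafforgue--Vinberg degeneration}\label{s:degeneration}

\subsection{The Vinberg semigroup and the degeneration}

Fix $T\subset B\subset G$, with simple roots $\alpha_i$ and simple coroots $\check\alpha_i$. Let $P=MU$ be a proper standard parabolic, $P^-=MU^-$ its opposite, and $J$ the set of indices $i$ for which $\alpha_i$ is not a root of $M$. Let $A=\BA^J\subset\BA^r$ be the submonoid on which the other coordinates equal $1$, and let $\Vin\to A$ be the restriction of the Vinberg semigroup. It is an affine monoid with an action of $G\times G$. We use the following facts; see \cite[Sec.~2]{Sch2} and \cite{Wa}.

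There is a multiplicative section $\Fs:A\to\Vin$ that commutes with $M$. The monoid $\Vin$ acts on the Weyl module of highest weight $\omega$, and $\Fs(t)$ acts on the weight space $\omega-\sum n_i\alpha_i$ by $\prod_{i\in J}t_i^{n_i}$. The \emph{non-degenerate locus} $G\Fs(A)G$ is open and contains the fibers over $\BG_m^J$. The \emph{big cell} $U^-\Fs(A)P\cong U^-\times A\times P$ is open as well.

The idempotent $e=\Fs(0)$ satisfies $Ue=eU^-=e$ and has stabilizer $P\times_MP^-$. The closed submonoid $\overline M=e\Vin e$ has unit group $M$, which is its intersection with the non-degenerate locus. For $g\in G$, the element $ege$ is a unit if and only if $g\in U^-P$. For $\SL_2$, the monoid $\Vin$ consists of all $2\times2$ matrices, and $\Fs(t)=\mathrm{diag}(1,t)$.

The restriction of $\VinBun_G$ to $A$ is
$$\CV=\Maps_{gen}\bigl(X,\ G\backslash\Vin/G\ \supset\ G\backslash G\Fs(A)G/G\bigr).$$
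Its points are triples $(F_1,F_2,\varphi)$, consisting of two $G$-bundles and a section $\varphi$ of the associated twist of $\Vin$. The \emph{defect-free locus}, where $\varphi$ is everywhere non-degenerate, is smooth over $A$ of relative dimension $d=\dim\Bun_G$. Let $\CV_0$ be the fiber over $0\in A$. For a tuple $\gamma=(m_i)_{i\in J}$ of positive integers, let $\CV_\gamma\to\BA^1$ be the pullback of $\CV$ along $t\mapsto(t^{m_i})$.

\subsection{The defect stratification}

Let $\Lambda=\pi_1(M)$, let $\bar\alpha_i\in\Lambda$ be the class of $\check\alpha_i$ for $i\in J$, and let $\Lambda^+$ be the monoid that these classes generate. It defines a partial order on $\Lambda$. For $\theta=\sum n_i\bar\alpha_i\in\Lambda^+$ put $X^\theta=\prod X^{(n_i)}$. The stack
$$\CH=\Maps_{gen}(X,\ M\backslash\overline M/M\supset M\backslash M/M)=\coprod_{\theta\in\Lambda^+}\CH^\theta$$
parametrizes positive modifications $F_M\to F'_M$ of $M$-bundles, where $\theta=\deg F_M'-\deg F_M$. Such a modification has a divisor in $X^\theta$. At each point of the divisor it has a \emph{type}, which is an $M$-dominant coweight. Composition of modifications defines a convolution $\star$ of sheaves on $\CH$.

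Drinfeld's compactification $\tBun_P$ is stratified by the stacks $\Bun_P\times_{\Bun_M}\CH^\theta$, and its connected components are proper over $\Bun_G$ \cite{BG1,BFGM}. Multiplication in $\Vin$ defines maps
$$\bar f_\theta:\ \tBun_P\tM\CH^\theta\tM\tBun_{P^-}\longrightarrow\CV_0 .$$
By \cite[Sec.~3]{Sch2}, the connected components of the open substacks
$$\Bun_P\tM\CH^\theta\tM\Bun_{P^-}$$
map isomorphically onto the strata of a locally finite stratification of $\CV_0$. On the other strata of its source, $\bar f_\theta$ composes the three modifications.

A point of $\CV_0$ thus has a canonical $P$-reduction of $F_1$, of some degree $d^+\in\Lambda$, and a canonical $P^-$-reduction of $F_2$, of some degree $d^-$. Its \emph{defect} is $d^+-d^-\in\Lambda^+$.

\begin{lemma}\label{l:proper}
The map $\bar f_\theta$ is proper once the degrees of the two $M$-bundles are fixed.
\end{lemma}

\begin{proof}
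The map is representable and of finite type, so we check the valuative criterion. Take a point $(F_1,F_2,\varphi)$ of $\CV_0$ over a discrete valuation ring $R$, with a lift over the fraction field. The two generalized reductions extend uniquely over $R$, and they are honest reductions at the generic point of the special fiber of $X_R$. At that point $\varphi$ lies in the twist of the closed subscheme $\overline M$, and it is invertible because it is non-degenerate. So the section of the twist of $\overline M$ is defined in codimension one on $X_R$. It extends uniquely, since $X_R$ is normal and $\overline M$ is affine.
\end{proof}

It follows that under specialization $d^+$ can only increase and $d^-$ can only decrease. For $\lambda\in\Lambda$ put $C^\pm_\lambda=\{d^\pm=\lambda\}$ and $C_\lambda=C^+_\lambda\cap C_\lambda^-$. We write
$$C_\lambda\xrightarrow{\ j^\pm\ }C^\pm_\lambda\xrightarrow{\ i^\pm\ }\CV_0$$
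for the inclusions. The $C_\lambda$ are the open and closed pieces of the defect-free locus. Over $C^-_\lambda$ the proper map $\bar f_0$, taken in degree $\lambda$, is bijective on geometric points. It therefore identifies
\begin{equation}\label{e:C}
C^-_\lambda=\tBun_{P,\lambda}\tM\Bun_{P^-,\lambda},
\end{equation}
and symmetrically for $C^+_\lambda$.

\subsection{Partitions and the nodal locus}

Decompose $\cu=\bigoplus_{\eta\in\Delta}\cu_\eta$ into weight spaces for the center of $\check M$, so that $\Delta\subset\Lambda^+$. Each $\cu_\eta$ is an irreducible $\check M$-module \cite[Sec.~1]{BFGM}. Let $\mu_\eta$ be its highest weight. We call $\eta$ \emph{simple} if it is one of the $\bar\alpha_i$.

A \emph{partition} $K$ is a finite multiset in $\Delta$, with multiplicities $n_\eta$. Put
$$|K|=\sum n_\eta,\qquad\theta(K)=\sum n_\eta\eta,\qquad S_K=\prod S_{n_\eta}.$$
Let $\CH^K\subset\CH^{\theta(K)}$ be the smooth locally closed substack of modifications at $|K|$ distinct points, of which $n_\eta$ have type $\mu_\eta$. Ordering the points gives an $S_K$-torsor over $\CH^K$. For a representation $\rho$ of $S_K$, let $\IC(K,\rho)$ be the IC-extension of the associated local system.

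The convolution of $n$ sheaves $\IC(\{\eta_j\},1)$ is the direct image, under a finite map, of a fusion product. The latter is universally locally acyclic over $X^n$ \cite[Sec.~5]{MV}. So the convolution is the intermediate extension from the locus of distinct points, and the $\IC(K,\rho)$ with $\rho$ irreducible are the direct summands of such convolutions. Hence their cohomology sheaves are lisse along every $\CH^{K'}$, and
\begin{equation}\label{e:fusion}
\IC(K,\rho)\star\IC(K',\rho')=\IC\bigl(K+K',\Ind_{S_K\times S_{K'}}^{S_{K+K'}}\rho\boxtimes\rho'\bigr).
\end{equation}

Let $\CV^K=\Bun_P\times_{\Bun_M}\CH^K\times_{\Bun_M}\Bun_{P^-}\subset\CV_0$. The \emph{nodal locus} $\CN$ is the union of the $\CV^K$ for which all elements of $K$ are simple, including $K=\emptyset$.

\section{Statement of main theorems}\label{s:statements}

\subsection{Preliminaries about nearby cycles}

Let $\Psi=\Psi_\gamma$ be the full nearby cycles of the sheaf $E[d](\tfrac d2)$ for $\CV_\gamma\to\BA^1$. It is a self-dual perverse sheaf on $\CV_0$. Nearby cycles commute with smooth pullback and satisfy the K\"unneth formula for fiber products over $\BA^1$ \cite[Sec.~4]{Il}.

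Theorem C shows that the monodromy of $\Psi$ is unipotent, so $\Psi$ is also the unipotent nearby cycles sheaf used in \cite{Sch1}. For $E=\Ql$ let $N:\Psi\to\Psi(-1)$ be the logarithm of the monodromy. By Gabber's theorem \cite[Sec.~5]{BB} its monodromy filtration is the weight filtration, and the Lefschetz-$\mathfrak{sl}_2$ acts on $\gr\Psi$.

Let $\Pi$ be the nearby cycles sheaf of the family $xy=t$, normalized in the same way. Its graded pieces are $\delta_0(\half)$, the IC-sheaf of the two axes, and $\delta_0(-\half)$. The family $xy=t^m$ has the same nearby cycles, with $N$ multiplied by $m$.

\subsection{The nearby cycles sheaf}

\begin{thmA}
Let $E=\Ql$.
\begin{itemize}
\item[(a)] Near a point of $\CV^K$ with $K=\{\bar\alpha_{i_1},\dots,\bar\alpha_{i_n}\}$, the family $\CV\to A$ is smooth-locally isomorphic to $\{x_1y_1=t_{i_1},\dots,x_ny_n=t_{i_n}\}\to A$. In particular $u:\CN\to\CV_0$ is an open immersion. Smooth-locally $\Psi_\gamma|_\CN$ is $\Pi^{\boxtimes n}$, with $N=\sum_j m_{i_j}N^{(j)}$, where $N^{(j)}$ is the monodromy of the $j$-th factor.
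\item[(b)] We have $\Psi_\gamma=u_{!*}(\Psi_\gamma|_\CN)$, and $N$ is the unique extension of $N|_\CN$.
\item[(c)] There are a perverse sheaf $\Psi_P$ and commuting maps $N_i:\Psi_P\to\Psi_P(-1)$, for $i\in J$, such that $(\Psi_\gamma,N)\cong(\Psi_P,\sum m_iN_i)$ for every $\gamma$.
\end{itemize}
\end{thmA}

\subsection{Parabolic Picard--Lefschetz oscillators}

Let $V=\Ql(\half)\oplus\Ql(-\half)$ be the standard representation of the Lefschetz-$\mathfrak{sl}_2$. Define
$$\CP^\theta=\bigoplus_{\theta(K)=\theta}\IC\bigl(K,\ V^{\otimes|K|}\otimes\sgn\bigr),$$
where $S_K$ permutes the tensor factors. For $\SL_2$ these are the oscillators of \cite{Sch1}. For a complex $F$ on $\CH^\theta$ put
$$\langle F\rangle=\bar f_{\theta,*}\bigl(\IC_{\tBun_P}\bM F\bM\IC_{\tBun_{P^-}}\bigr).$$

\begin{thmB}
Let $E=\Ql$. There is an isomorphism of perverse Weil sheaves with an action of the Lefschetz-$\mathfrak{sl}_2$
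$$\gr\Psi_\gamma\;\cong\;\bigoplus_{\theta\in\Lambda^+}\langle\CP^\theta\rangle .$$
The summand $\langle\CP^\theta\rangle$ is the intermediate extension of the pullback of $\CP^\theta$ to the locus of defect $\theta$.
\end{thmB}

\subsection{The Wakimoto filtration}

Let $E_\lambda$ be the sheaf $E[d](\tfrac d2)$ on $C_\lambda$.

\begin{thmC}
Let $E$ be $\Ql$ or $\BZ/\ell^n$.
\begin{itemize}
\item[(a)] For both signs, $(i^\pm)^*\Psi=j^\pm_*E_\lambda$ and $(i^\pm)^!\Psi=j^\pm_!E_\lambda$.
\item[(b)] The complex $\CW_\lambda=i^+_*j^+_!E_\lambda$ is isomorphic to $i^-_!j^-_*E_\lambda$ and is perverse.
\item[(c)] For any total order on $\Lambda$ refining the partial order, $\Psi$ has a decreasing, locally finite filtration by perverse subsheaves with graded pieces $\CW_\lambda$. The inertia group preserves this filtration and acts trivially on each $\CW_\lambda$.
\end{itemize}
\end{thmC}

By (b) and \eqref{e:C}, the sheaf $\CW_\lambda$ is the direct image under $\bar f_0$ of the product of two extensions of the constant sheaf: the $*$-extension to $\tBun_{P,\lambda}$ and the $!$-extension to $\tBun_{P^-,\lambda}$.

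\section{Local models for $\VinBun_G$}\label{s:local}

\subsection{Definition and known properties}

The quotient of the big cell by $U^-\times P$ is $A$. Put
$$Y=\Maps_{gen}(X,\ U^-\backslash\Vin/P\supset A),\qquad S=\Maps_{gen}(X,\ \overline M/M\supset\mathrm{pt}).$$
A point of $Y$ is a point of $\CV$ together with a $U^-$-reduction of $F_1$ and a $P$-reduction of $F_2$, such that $\varphi$ is generically in the big cell. The space $S$ is the fiber of $\CH$ over the trivial bundle $F_M'$.

The map $x\mapsto exe$ induces $\pi:Y\to S$, and the inclusion $\overline M\subset\Vin$ induces a section $s:S\to Y$. Let $Y^\theta$ and $S^\theta$ be the parts of degree $\theta$, and define $Y_0^\theta$ and $Y^\theta_\gamma$ as for $\CV$. The functions $d^\pm$ on $Y_0^\theta$ are pulled back from $\CV_0$. We use the following properties from \cite[Sec.~6]{Sch2}; compare \cite[Sec.~2, 3]{BFGM}.

\begin{itemize}
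\item[(Y1)] $Y^\theta$ is a separated scheme of finite type over $A\times X^\theta$, and its formation is \'etale local on $X$. The group of jets of $M$ along the divisor acts compatibly on $Y^\theta$ and $S^\theta$.
\item[(Y2)] Over the locus of disjoint divisors in $X^{\theta_1}\times X^{\theta_2}$, the pullback of $Y^{\theta_1+\theta_2}$ is $Y^{\theta_1}\times_AY^{\theta_2}$, compatibly with $\pi$, $s$ and the defect.
\item[(Y3)] Let $v\in\CV_0$ have defect $\theta$, and let $y\in S^\theta$ have the same divisor and types as the modification attached to $v$. Then there is a pointed scheme with smooth maps over $A$ to $(\CV,v)$ and to $(Y^\theta,s(y))$. On the special fiber these two maps match the divisors and types of the defect, and they match $d^\pm$ up to a common constant.
\end{itemize}

We call a scheme as in (Y3) a \emph{chart}. We recall how it arises. Let $Y_{rel}$ be the version of $Y$ with $P^-$ in place of $U^-$; it is smooth-locally $Y\times\Bun_M$. One lifts $v$ to $Y_{rel}$ by choosing two reductions that are transversal to the canonical ones along the defect divisor, and at which $\Bun_{P^-}$ and $\Bun_P$ are smooth over $\Bun_G$. Then $Y_{rel}\to\CV$ is smooth at the lift. Factorization splits off a defect-free factor, which is smooth over $A$, and the remaining point lies in the section.

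\subsection{Two contractions}

Conjugation by $\Fs(a)$ on $U^-$, and by $\Fs(b)^{-1}$ on $P$, extends from $\BG_m^J$ to all $a,b\in A$. So $x\mapsto\Fs(a)x\Fs(b)$ defines an action of the monoid $A\times A$ on $U^-\backslash\Vin/P$, and this action preserves the big cell. Restricting along $\gamma$, we obtain an action of the monoid $\BA^2$ on $Y^\theta_\gamma$, under which $(a,b)$ multiplies $t$ by $ab$.

Let $r^+$ and $r^-$ be the actions of $(1,0)$ and $(0,1)$, that is, $x\mapsto xe$ and $x\mapsto ex$. They are retractions onto closed subschemes $Z^\pm\subset Y_0^\theta$, which are the Zastava spaces for $P$ and $P^-$. We have $Z^+\cap Z^-=S^\theta$ and $r^+r^-=\pi$. The maps $r^\pm$ and $\pi$ are affine by Subsection \ref{ss:conventions}.

\begin{lemma}\label{l:zastava}
\leavevmode
\begin{itemize}
\item[(a)] On $Y^\theta_0$ the elements $(1,b)$ preserve $d^+$, and the elements $(a,1)$ preserve $d^-$. Moreover $Z^+=\{d^-=-\theta\}$ and $Z^-=\{d^+=0\}$.
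\item[(b)] The map $r^+$ sends each fiber over $t\ne0$ isomorphically onto the defect-free locus $Z^\circ\subset Z^+$, and similarly for $r^-$. In particular the open immersions $j^\pm$ are affine.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Right multiplication does not change $F_1$. It also does not change the generic $P$-reduction of $F_1$, which is determined by the $U^-$-component of $\varphi$ in the big cell. So it preserves $d^+$, and the other case is symmetric.

Locally on $X$ write $\varphi=g_1mg_2$, with $g_1,g_2$ valued in $G$ and $m$ valued in $\overline M$. Then $e\varphi e=(eg_1e)\,m\,(eg_2e)$, and the last factor is a modification of degree $d^-+\theta$. This degree vanishes exactly when $g_2$ takes all its values in $U^-P$, that is, when the two reductions of $F_2$ are everywhere transversal. In that case $F_2$ is induced from an $M$-bundle, and $\varphi=\varphi e$ in the resulting frames. The converse is clear, and the case of $Z^-$ is symmetric.

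(b) Since $Ge=G/U$, both the fiber and $Z^\circ$ are the degree $\theta$ part of $\Maps_{gen}(X,U^-\backslash G/P\supset\mathrm{pt})$, and $r^+$ identifies them. So $Z^\circ\to Z^+$ is a closed immersion followed by the affine map $r^+$. A chart at a point of $C_\lambda^-$ identifies $j^-$ with this map, by (a). The case of $j^+$ is symmetric.
\end{proof}

\begin{lemma}\label{l:attractor}
Let $\theta\neq0$, and let $c\in\BG_m$ act on $Y^\theta_\gamma$ by $(c,c^{-1})$. This action preserves $t$. Its attractor is $Z^+$ and its fixed locus is $S^\theta$.
\end{lemma}

\begin{proof}
The action is fiberwise for the affine map $\pi$, so the attractor is a closed subscheme. It contains $Z^+$, on which $c$ acts as $(c,1)$.

Let $y$ be a point of the attractor. Then so is $r^-(y)\in Z^-$. On $Z^-$ the inverse action is a contraction onto $S^\theta$, and $Z^-$ is affine over $S^\theta$. Hence $r^-(y)\in S^\theta$. Points of $S^\theta$ have defect $\theta\ne0$, so $t(y)=0$ by Lemma \ref{l:zastava}(b). By Lemma \ref{l:zastava}(a) we get $d^-(y)=d^-(r^-y)=-\theta$, so that $y\in Z^+$. Finally, the fixed points in $Z^+$ form $S^\theta$.
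\end{proof}

\subsection{Explicit equations for a simple coroot}

\begin{lemma}\label{l:node}
Let $i\in J$ and $\eta=\bar\alpha_i$. The locus of type $\mu_\eta$ is open in $S^\eta$. Over this locus, $Y^\eta$ is smooth-locally isomorphic over $A$ to $\{xy=t_i\}$.
\end{lemma}

\begin{proof}
The fibers of $S^\eta\to X$ are the closures of the orbit of type $\mu_\eta$ \cite[Sec.~1]{BFGM}. This orbit contains $\check\alpha_i(z)$, where $z$ is a local coordinate on $X$. By (Y1) it suffices to compute the fiber of $\pi$ over $\check\alpha_i(z)$.

Put $O=R[\![z]\!]$ and $F=R(\!(z)\!)$. An $R$-point of the fiber consists of $t\in A(R)$, $u^-\in U^-(O)\backslash U^-(F)$ and $u\in U(F)/U(O)$ such that
$$\varphi=u^-\,\check\alpha_i(z)\,\Fs(t)\,u\ \in\ \Vin(O).$$
Let $v_j$ be the highest weight vector of the $j$-th fundamental Weyl module. For $j\neq i$ the vector $\varphi v_j=u^-v_j$ is integral. Under the unipotent radical of $B^-$, the tuple $(v_j)_{j\ne i}$ has a closed orbit, and its stabilizer is the root subgroup of $-\alpha_i$. So we may take $u^-=x_{-\alpha_i}(a/z)$ with $a\in F$. Dually we may take $u=x_{\alpha_i}(b/z)$.

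On the weight spaces $\omega_i$ and $\omega_i-\alpha_i$ of the $i$-th fundamental module, $\varphi$ acts by
$$\begin{pmatrix}z&b\\ a&(ab+t_i)/z\end{pmatrix}.$$
Hence $a,b\in O$. They are well defined modulo $z$, so we take $a,b\in R$, and then $ab+t_i=0$.

Conversely, suppose that this equation holds. If $t\in\BG_m^J$, then $\varphi=g\,\Fs(t)$, where $g$ is the image of $\bigl(\begin{smallmatrix}z&b/t_i\\a&0\end{smallmatrix}\bigr)\in\SL_2(O)$. So $\varphi$ is integral. Integrality is a closed condition, and the hypersurface $ab+t_i=0$ is reduced and irreducible. Thus $\varphi$ is integral on all of it.
\end{proof}

Theorem A(a) follows from this lemma, (Y2), (Y3) and the K\"unneth formula. The locus $\CN$ is open because, in these product charts, every point of the special fiber is again nodal.

\section{The Wakimoto filtration}\label{s:wakimoto}

We prove Theorem C.

\subsection{Restriction to $C^\pm_\lambda$}

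On $C_\lambda$ the family is smooth, so $\Psi|_{C_\lambda}=E_\lambda$, with trivial action of inertia. To prove that $(i^-)^*\Psi=j^-_*E_\lambda$, we must show that $(i^-)^*\Psi$ has zero $!$-restriction to every stratum of defect $\theta\neq0$.

A chart at a point of such a stratum identifies $C^-_\lambda$ with $Z^+\subset Y_0^\theta$, and it identifies the stratum with $S^\theta$. So we need $s^!(\Psi|_{Z^+})=0$, where $\Psi$ now denotes the nearby cycles of $Y^\theta_\gamma$. By the contraction principle this complex is $\pi_!(\Psi|_{Z^+})$. By Lemma \ref{l:attractor} it is the hyperbolic restriction of $\Psi$ for the action $(c,c^{-1})$.

Hyperbolic restriction of equivariant complexes commutes with nearby cycles, by the Corollary in the introduction of \cite{Ri}. The general fiber has no fixed points, so the hyperbolic restriction of $\Psi$ is zero. The case of $i^+$ is symmetric, and the formulas for $(i^\pm)^!$ follow by duality. This proves (a).

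\subsection{The sheaves $\CW_\lambda$}

The complex $\CW_\lambda$ is supported on the closed set $\{d^-\le\lambda\le d^+\}$, in which $C^-_\lambda$ is open. By open base change its restriction to $C_\lambda^-$ is $j^-_*E_\lambda$. So for the isomorphism in (b) we must show that its stalk vanishes at every point $v$ with $d^-(v)<\lambda\le d^+(v)$.

Pass to a chart at $v$, and let $\theta$ be the defect of $v$. Then $C^+_\lambda$ becomes $C=\{d^+=\lambda'\}\subset Y_0^\theta$ for some $\lambda'>-\theta$. The complex $\CW_\lambda$ becomes the $*$-direct image to $Y_0^\theta$ of the complex $F$ on $C$ that is the extension by zero of the constant sheaf on the defect-free locus.

By Lemma \ref{l:zastava}(a), the action of the elements $(1,b)$ preserves $C$ and contracts it onto $C\cap Z^+$. Apply the contraction principle first on $Y_0^\theta$ and then on $C$. It shows that $\CW_\lambda|_{Z^+}=r^+_*\CW_\lambda$ is the direct image of $F|_{C\cap Z^+}$. On $C\cap Z^+$ the defect is $\lambda'+\theta\neq0$, so $F$ vanishes there. Since $v$ corresponds to a point of $Z^+$, the stalk at $v$ is zero.

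The maps $j^\pm$ are affine, so $j^+_!E_\lambda$ and $j^-_*E_\lambda$ are perverse. The functor $i^+_*$ is left t-exact and $i^-_!$ is right t-exact. Hence $\CW_\lambda$ is perverse, which proves (b).

\subsection{The filtration}

For the chosen total order, the loci $\{d^+\geq\lambda\}$ and $\{d^+>\lambda\}$ are closed. Let $\Psi_{\geq\lambda}$ and $\Psi_{>\lambda}$ be the direct images of the $!$-restrictions of $\Psi$ to them. By (a) there is a triangle
$$\Psi_{>\lambda}\longrightarrow\Psi_{\geq\lambda}\longrightarrow i^+_*(i^+)^!\Psi=\CW_\lambda\xrightarrow{\ +1\ }.$$
Locally only finitely many $\lambda$ occur. So (b) and descending induction show that the $\Psi_{\geq\lambda}$ are perverse subsheaves of $\Psi$.

The construction is functorial, so inertia preserves the filtration. Its action on $\CW_\lambda=i^+_*j^+_!E_\lambda$ is induced by its action on $E_\lambda$, and is therefore trivial. This proves (c). \qed

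\section{The weight-monodromy filtration}\label{s:graded}

In this section $E=\Ql$, and we prove Theorem B.

\subsection{Intermediate extensions from the strata}

Put
$$\CU^\theta=\bigoplus_{\theta(K)=\theta}\IC(K,1)[|K|](\tfrac{|K|}2).$$
We use two known results, together with their analogues for $P^-$.
\begin{itemize}
\item The $*$-restriction of $\IC_{\tBun_P}$ to the stratum of defect $\theta$ is $\IC_{\Bun_P}\boxtimes_{\Bun_M}\CU^\theta$ \cite[Theorems 1.12 and 4.5]{BFGM}. On a fiber over $X^\theta$, this is the Satake image of $\bigoplus_i\mathrm{Sym}^i(\cu)[2i](i)$.
\item The sheaf $\IC_{\tBun_P}$ is universally locally acyclic over $\Bun_M$ \cite[Theorem 5.1.5]{BG1}.
\end{itemize}

For $F$ on $\CH^\theta$, let $\IC\star F$ denote the direct image of $\IC_{\tBun_P}\boxtimes_{\Bun_M}F$ under the proper map $\tBun_P\times_{\Bun_M}\CH^\theta\to\tBun_P$.

\begin{lemma}\label{l:ic}
Let $F=\IC(K,\rho)$ and $\theta=\theta(K)$. The restriction of $\langle F\rangle$ to the locus of defect $\theta'$ is the normalized pullback of
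$$\bigoplus_{\theta_1+\theta+\theta_2=\theta'}\CU^{\theta_1}\star F\star\CU^{\theta_2}.$$
The same holds for $\IC\star F$, with $\theta_2=0$. Both constructions commute with Verdier duality, and both give the intermediate extension from the locus of defect $\theta$.
\end{lemma}

\begin{proof}
The formula follows from proper base change. Compatibility with duality follows from properness and local acyclicity. By \eqref{e:fusion}, the restriction lies in strictly negative perverse degrees when $\theta'\neq\theta$. Applying this to the dual of $F$ gives the corresponding bound for the $!$-restrictions. The two bounds characterize the intermediate extension.
\end{proof}

\subsection{The class of $\Psi$ in the Grothendieck group}

Let $\tau$ denote the twist $(\half)$. Consider formal sums $a=\sum_\theta a_\theta$, where $a_\theta$ is a $\BZ[\tau^{\pm1}]$-linear combination of the classes $[\IC(K,\rho)]$ with $\theta(K)=\theta$. By \eqref{e:fusion} these form a commutative ring under convolution. It is a completed tensor product of rings of symmetric functions, one for each $\eta\in\Delta$. Put
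$$\mathbf h=\sum_K(-\tau)^{|K|}[\IC(K,1)]=\sum_\theta[\CU^\theta],\qquad\mathbf e(w)=\sum_Kw^{|K|}[\IC(K,\sgn)].$$
The relation between complete and elementary symmetric functions, and the decomposition of $V$ into its two weight lines, give
\begin{equation}\label{e:koszul}
\mathbf h\,\mathbf e(\tau)=1,\qquad\sum_\theta[\CP^\theta]=\mathbf e(\tau)\,\mathbf e(\tau^{-1}).
\end{equation}

We say that a complex on $\tBun_P$ or on $\CV_0$ has \emph{total class} $a$ if, for each $\theta$, its $*$-restriction to the locus of defect $\theta$ has the class of the normalized pullback of $a_\theta$. The total class determines the class in the Grothendieck group. By Lemma \ref{l:ic}, the total classes of $\IC\star F$ and $\langle F\rangle$ are $\mathbf h[F]$ and $\mathbf h[F]\mathbf h$.

Let $j:\Bun_P\to\tBun_P$ be the inclusion. The sheaf $j_!\IC_{\Bun_P}$ has total class $1=\mathbf h\,\mathbf e(\tau)$, so
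$$[j_!\IC_{\Bun_P}]=\sum_K\tau^{|K|}\,[\IC\star\IC(K,\sgn)].$$
Verdier duality replaces $\tau$ by $\tau^{-1}$ in this formula. Hence $j_*\IC_{\Bun_P}$ has total class $\mathbf h\,\mathbf e(\tau^{-1})$.

By Theorem C(a), \eqref{e:C} and smooth base change, $\Psi$ has the same total class. By \eqref{e:koszul},
$$\mathbf h\,\mathbf e(\tau^{-1})=\mathbf h\cdot\Bigl(\sum_\theta[\CP^\theta]\Bigr)\cdot\mathbf h .$$
So the two sides of Theorem B have the same class in the Grothendieck group.

\subsection{Semisimplicity and the Lefschetz-$\mathfrak{sl}_2$}

The right hand side of Theorem B is a semisimple Weil sheaf, by Lemma \ref{l:ic}. We show the same for $\gr\Psi$.

Each graded piece is pure, hence geometrically semisimple \cite[5.3.8]{BBD}. Splitting according to supports, we can therefore write $\gr\Psi$ as the sum of the IC-extensions of graded Weil local systems $\mathcal E_K$ on the $\CV^K$. If $K=\{\eta\}$, then $\mathcal E_K$ is the sum of two graded pieces of rank one, of weights $1$ and $-1$.

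For $K=\{\eta_1,\dots,\eta_n\}$ we use (Y2), (Y3) and the K\"unneth formula. They show that, on a chart, $\mathcal E_K$ is the exterior product of the $\mathcal E_{\{\eta_j\}}$. So it becomes a sum of local systems of rank one. The Weil group of the part of the chart lying over a component of $\CV^K$ has image of finite index in the Weil group of that component. In characteristic zero, semisimplicity can be tested on a subgroup of finite index. Thus $\mathcal E_K$ is semisimple.

The two sides of Theorem B are now isomorphic as Weil sheaves. On both sides the Cartan weight equals the weight. So the primitive parts have the same classes, and by semisimplicity they are isomorphic. The Lefschetz decomposition then gives an isomorphism compatible with $\mathfrak{sl}_2$. \qed

\section{The intermediate extension property}\label{s:intermediate}

Until Subsection \ref{ss:torsion} we take $E=\Ql$.

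\subsection{The top stalk for a single root}

Let $\eta\in\Delta$. The lowest weight of $\cu_\eta$ is a coroot $\check\beta$; let $\beta$ be the corresponding root. The Zastava space $Z^+\subset Y_0^\eta$ has dimension $\langle2\rho_G-2\rho_M,\check\beta\rangle$. The locus of type $\mu_\eta$ in $S^\eta$ has dimension $1-\langle2\rho_M,\check\beta\rangle$. Its codimension in $Z^+$ is therefore
$$c_\eta=\langle2\rho_G,\check\beta\rangle-1 .$$
If $\eta$ is not simple, then $\check\beta$ is not a simple coroot, and $c_\eta\geq3$.

Let $\St_\eta$ be the stalk, at a point of this locus, of the $*$-extension of $\Ql$ from $Z^\circ$ to $Z^+$. By (Y1) it depends neither on the point nor on the curve. By (Y2), (Y3) and Theorem C(a), we have for $v\in\CV^K$
\begin{equation}\label{e:stalk}
\Psi_v\cong\bigotimes_\eta\St_\eta^{\otimes n_\eta}[d](\tfrac d2),\qquad\dim\CV^K=d-\sum_\eta n_\eta c_\eta .
\end{equation}

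\begin{proposition}\label{p:top}
We have $H^q(\St_\eta)=0$ for $q>c_\eta$. If $\eta$ is not simple, then $H^{c_\eta}(\St_\eta)=0$ as well.
\end{proposition}

\begin{proof}
Write $c=c_\eta$. By Theorem B and Lemma \ref{l:ic}, all composition factors of $\Psi$ have lisse cohomology sheaves along $\CV^{\{\eta\}}$. Exactly two of them have a given component of $\CV^{\{\eta\}}$ as a dense subset of their support, and these have weights $1$ and $-1$. Along that component, the stalks of the others lie in degrees $<c-d$. By \eqref{e:stalk}, it follows that $H^q(\St_\eta)=0$ for $q>c$, and that the only possible weights of $H^c(\St_\eta)$ are $c-1$ and $c+1$.

From now on $\eta$ is not simple, so that $c>1$.

\smallskip
\emph{Step 1: the stalk as the cohomology of a smooth variety.}
Take $X=\BP^1$, with coordinate $z$, and restrict to divisors supported on $\BA^1$. A $U^-$-bundle on $\BP^1$ is trivial, and a trivialization is determined by its value at $\infty$. So $Z^\circ$ is the smooth variety of maps $\phi:\BP^1\to G/P$ of degree $\eta$ with $\phi(\infty)=P$. The torus $\BT=T\times\BG_m$ acts on it by
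$$((g,b)\phi)(z)=g\,\phi(b^{-1}z),$$
compatibly with an action on $S^\eta$. Let $y\in S^\eta$ be the $\BT$-fixed point given by the modification $\check\beta(z)$ at $0$.

A first-order deformation of $y$ is still a modification at $0$. So the tangent space $T_yS^\eta$ embeds into the tangent space of the affine Grassmannian of $M$, which is the translate of $z^{-1}\mathfrak m[z^{-1}]$ by $\check\beta(z)$. The cocharacter $b\mapsto(\check\beta(b),b)$ has only positive weights on this space. The scheme $S^\eta$ is quasi-projective, with a $\BT$-linearized ample bundle. Hence $y$ has a $\BT$-stable affine open neighborhood $D$ which this cocharacter contracts to $y$.

Let $W\subset Z^\circ$ be the preimage of $D$ under $\pi$. The contraction principle, applied on $Z^+$ and then on $D$, gives
$$H^*(\St_\eta)=H^*(W).$$
Since $W$ is smooth, $H^q(W)$ has weights $\geq q$ \cite[3.3.5]{De}. Therefore $H^c(W)$ is pure of weight $c+1$.

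\smallskip
\emph{Step 2: a subtorus with one fixed curve.}
Let $\BT'\subset\BT$ be the graph of $\beta:T\to\BG_m$. Near $\infty$, write a map $\phi$ in the coordinates given by the root subgroups $x_{-\alpha}$ of $U^-$. The coefficient of $z^{-n}$ in the coordinate indexed by $\alpha$ has $\BT'$-weight $n\beta-\alpha$. This weight vanishes only for $n=1$ and $\alpha=\beta$. So the $\BT'$-fixed points of $Z^\circ$ are among the maps
$$\phi_a(z)=x_{-\beta}(a/z)P,\qquad a\neq0 .$$
These maps are indeed fixed. In $\SL_2$ we have
$$\begin{pmatrix}1&0\\a/z&1\end{pmatrix}\begin{pmatrix}z&-1/a\\0&1/z\end{pmatrix}=\begin{pmatrix}z&-1/a\\a&0\end{pmatrix},$$
which shows that $\phi_a$ has degree $\eta$ and that $\pi(\phi_a)=y$. Thus $W^{\BT'}\cong\BG_m$.

\smallskip
\emph{Step 3: a class of degree one.}
Let $F_M$ be the universal $M$-bundle on $\BP^1\times S^\eta$. Consider the $\BT$-equivariant line bundle
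$$\mathcal L=\det R\Gamma\bigl(\BP^1,\mathfrak g_{F_M}(-\infty)\bigr)$$
on $S^\eta$, and let $\chi$ be the character of its fiber at $y$. At $y$, the root space $\mathfrak g_\alpha$ gives a line bundle of degree $-\langle\alpha,\check\beta\rangle$. So $\chi|_T=\pm\sum_\alpha\langle\alpha,\check\beta\rangle\alpha$, where the sum is over all roots. Pairing with $\check\beta$ shows that $\chi\neq0$.

Over $Z^\circ$, the bundle $\mathfrak g_{F_M}$ is the associated graded of a filtration of the trivial bundle $\mathfrak g\otimes\mathcal O$. The complex $R\Gamma(\BP^1,\mathfrak g\otimes\mathcal O(-\infty))$ is zero, so $\pi^*\mathcal L$ is equivariantly trivial on $Z^\circ$. Since $D$ contracts to $y$, the equivariant Chern class of $\mathcal L|_D$ is $\chi\in H^2(B\BT)$. Hence $\chi$ maps to zero in $H^2_\BT(W)$.

In the spectral sequence $H^*(B\BT)\otimes H^*(W)\Rightarrow H^*_\BT(W)$ we therefore have
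$$d_2\xi=\chi\otimes1\qquad\text{for some }\xi\in H^1(W).$$
This equation has three consequences.
\begin{itemize}
\item The restriction of $\xi$ to $W^{\BT'}$ is nonzero, because $d_2$ of this restriction is $\chi\otimes1\neq0$.
\item The class $\xi$ lifts to a class $\tilde\xi\in H^1_{\BT'}(W)$. Indeed, $\chi|_{\BT'}$ vanishes in $H^2_{\BT'}(W)$, and $\BT'$ has a fixed point in $W$, so $\chi|_{\BT'}=0$.
\item Contract $d_2$ with a rational cocharacter on which $\chi$ takes the value $1$. This gives a derivation $\iota$ of $H^*(W)$ with $\iota\xi=1$. It lowers degrees by $1$ and weights by $2$.
\end{itemize}

\smallskip
\emph{Step 4: top classes are equivariant.}
Let $\omega\in H^c(W)$. Then $\xi\omega\in H^{c+1}(W)=0$. Applying $\iota$ gives
$$\omega=\xi\cdot\iota\omega .$$
The class $\iota\omega$ has degree $c-1$ and weight $c-1$. In the spectral sequence for $\BT'$, its differentials land in total degree $c$, where all weights are $\geq c$. So they vanish, and $\iota\omega$ lifts to $H^{c-1}_{\BT'}(W)$. Multiplying a lift by $\tilde\xi$, we obtain a lift $\tilde\omega\in H^c_{\BT'}(W)$ of $\omega$.

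\smallskip
\emph{Step 5: localization.}
Since $H^q(W)=0$ for $q>c$, projection to the top row of the spectral sequence is an $H^*(B\BT')$-linear map
$$\epsilon:\ H^*_{\BT'}(W)\longrightarrow H^{*-c}(B\BT')\otimes H^c(W).$$
It sends $\tilde\omega$ to $1\otimes\omega$. It kills $1$ and $\tilde\xi$, because $c>1$.

By the localization theorem, restriction to $W^{\BT'}\cong\BG_m$ is an isomorphism modulo $H^*(B\BT')$-torsion. The restrictions of $1$ and $\tilde\xi$ form a basis of $H^*_{\BT'}(W^{\BT'})$. So $1$ and $\tilde\xi$ generate $H^*_{\BT'}(W)$ modulo torsion. The target of $\epsilon$ is a free module, hence $\epsilon=0$. Therefore $\omega=0$.
\end{proof}

\subsection{Proof of Theorem A(b)}

We must show that, on any quasi-compact open substack, $\Psi$ has no nonzero subobject or quotient supported outside $\CN$. By self-duality it suffices to treat quotients.

Let $L$ be a simple quotient supported outside $\CN$. By Theorem B it is the IC-extension of a local system on a component of some $\CV^K$, where $K$ contains a non-simple element. Let $\delta=\dim\CV^K$, and let $v$ be a general point of this component. The kernel of $\Psi\to L$ is perverse, so its stalk at $v$ vanishes in degree $1-\delta$. Hence $H^{-\delta}(\Psi_v)$ surjects onto $H^{-\delta}(L_v)\neq0$.

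On the other hand, \eqref{e:stalk} and Proposition \ref{p:top} give
$$H^{-\delta}(\Psi_v)\cong\bigotimes_\eta H^{c_\eta}(\St_\eta)^{\otimes n_\eta}=0 .$$
This contradiction proves that $\Psi=u_{!*}(\Psi|_\CN)$. The assertion about $N$ follows because $u_{!*}$ is fully faithful. \qed

\subsection{Proof of Theorem A(c)}

By (b) it suffices to prove the assertion on $\CN$. We first use finite coefficients. For $n$ prime to $p$, let $j_n$ be the base change to $\CV$ of the $n$-th power map $\BG_m^J\to A$. Put
$$\Psi^\flat=\varinjlim_n\,(j_{n,*}E)|_\CN .$$
This complex does not involve $\gamma$, and it carries commuting actions of tame inertia groups indexed by $J$. Since $\gamma$ commutes with the $n$-th power maps, base change gives a map from $\Psi^\flat$ to the restriction to $\CN$ of the nearby cycles of $E$ on $\CV_\gamma$. Under this map the inertia group of $\BA^1$ acts through $\gamma$.

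By (a), the family $\CV\to A$ is smooth-locally a product over $i\in J$ of one-parameter families $Q_i\to\BA^1$. Here $Q_i$ is given by the equations $x_jy_j=t_i$ for those $j$ with $i_j=i$, and its nearby cycles are tame and unipotent. The K\"unneth map for $j_{n,*}$ identifies $\Psi^\flat$ with the exterior product of the nearby cycles of the $Q_i$.

The K\"unneth map for nearby cycles identifies the target with the same product, since nearby cycles do not change under the base changes $t\mapsto t^{m_i}$. Both K\"unneth maps are cup products, so they are compatible with our map. The latter is therefore an isomorphism.

Now pass to $\Ql$-coefficients, and shift and twist by $[d](\tfrac d2)$. Define $\Psi_P=u_{!*}\Psi^\flat$, and let $N_i$ be the logarithm of the $i$-th inertia action. \qed

\subsection{Sharpness}\label{ss:torsion}

The nodal locus cannot be shrunk by omitting a component of any of its strata $\CV^K$. Indeed, near such a component $\Psi$ has a subobject supported on it, namely the product of the subobjects $\delta_0(\half)\subset\Pi$.

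Theorem A(b) also fails for torsion coefficients. Take $G=\SL_2$, $E=\mathbb F_2$ and $\theta=2\bar\alpha$, so that $S^\theta=X^{(2)}$. By Theorem C(a) and the contraction principle, on the local model we have
$$s^!\Psi=\pi_!E_{Z^\circ}[4].$$
Off the diagonal, $\pi:Z^\circ\to X^{(2)}$ is a torsor under a two-dimensional torus. Over the diagonal its fibers are $\BG_m\times\BA^1$. So the lowest cohomology sheaf of $s^!\Psi$ lies in degree $-2$, and it is the extension by zero of the constant sheaf from the complement of the diagonal.

The boundary map from the constant sheaf $E[1]$ on the diagonal to this extension by zero, shifted by $[2]$, is nonzero. Its composite with the map to $s^!\Psi$ is nonzero too, because the remaining cohomology sheaves lie in degrees $\geq-1$. Hence $\Psi$ has a nonzero subobject supported on the diagonal, which lies outside the nodal locus.

\end{document}
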